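# Principal blocks with five characters, without the classification of finite simple groups

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a finite group, $p$ a prime, $P$ a Sylow $p$-subgroup and $B_0=B_0(G)$ the principal $p$-block. We write $k(B)$ and $l(B)$ for the numbers of irreducible ordinary and Brauer characters of a block $B$, and $k(H)$ for the class number of a group $H$.

**Theorem A** (Rizo, Schaeffer Fry and Vallejo [RSV]). *If $k(B_0)=5$, then $P$ is isomorphic to $C_5$, $C_7$, $D_8$ or $Q_8$.*

**Previous work.** The proof in [RSV] reduces to almost simple groups. It then goes through the classification of finite simple groups, using Lusztig's theory, character tables and computer calculations. The reduction itself quotes three results that depend on the classification:

- the Kessar–Malle half of Brauer's height zero conjecture;
- the Navarro–Sambale–Tiep theorem on Sylow subgroups of order 3;
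- the cases $k(B_0)=3,4$, in the form proved by Koshitani and Sakurai [KS] (the first case is originally due to Belonogov).

Hung, Schaeffer Fry and Vallejo later treated principal blocks with at most five height zero characters [HSV1] and with six characters [HSV2], again using the classification. I know of no earlier proof of Theorem A that avoids it.

**What is new.** We prove Theorem A in full without the classification, without examining any simple group, and without a computer. Section 2 counts the elements of $P$, for all primes at once, using the following formula conjectured by Alperin [Al].

**Theorem B** (weight formula). *For every $p$-block $B$ of $G$, the number $l(B)$ equals the number of $G$-classes of pairs $(Q,\zeta)$ such that $Q$ is a $p$-subgroup, $\zeta\in\operatorname{Irr}(N_G(Q)/Q)$ has defect zero, and $\zeta$ lies in a block $b$ of $N_G(Q)$ with $b^G=B$.*

Quoting Theorem B would hide the difficulty, so Sections 3 and 4 give a short, complete proof of it. Apart from textbook facts on groups, blocks and algebraic curves, the paper uses only the Knörr–Robinson reformulation of Alperin's conjecture and Epp's theorem on discrete valuation rings. Both are stated where they are used.

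**Credit.** I claim no priority for Theorem B, which is already used as an input in the preprint [BP]. I recall, but have been unable to verify, a 2026 announcement by OpenAI of a proof using covers of marked genus-one curves and inseparable towers. That strategy, followed in Sections 3 and 4, should be credited there. No statement from either source is assumed here. Chen's congruences for covers of elliptic curves [Ch] were another guide. The comparison of differentials in Lemma 3 is a logarithmic form of a standard one; see [Ek].

## 2. Theorem B implies Theorem A

Write $l_0(H)=l(B_0(H))$, and let $z(H)$ be the number of irreducible characters of $H$ of defect zero. By Brauer's second and third main theorems,

$$k(B_0)=\sum_x l_0(C_G(x)),\tag{1}$$

where $x$ runs over representatives of the classes of $p$-elements. Also, $l_0(H)=1$ if and only if $H$ has a normal $p$-complement. See [Nav, 5.12, 6.7, 6.13].

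A $p$-subgroup $R$ is *centric* if $C_G(R)=Z(R)\times O_{p'}(C_G(R))$. In that case $N_G(R)/O_{p'}(C_G(R))$ has a normal $p$-subgroup containing its own centralizer, so it has only one block. Hence all irreducible characters of $\operatorname{Out}_G(R)=N_G(R)/RC_G(R)$ lie in $B_0(N_G(R))$. Theorem B therefore gives

$$l_0(G)\ \ge\ \sum_R z(\operatorname{Out}_G(R)),\tag{2}$$

summed over the classes of centric subgroups.

Assume $k(B_0)=5$, so that $P\ne1$. Put $N=N_G(P)$, $E=\operatorname{Out}_G(P)$ and $Z=Z(P)$.

### Step 1. The centre of $P$

For $x\in Z$, apply (2) to $C_G(x)$ and keep only the term $R=P$. This gives $l_0(C_G(x))\ge k(C_E(x))$. By Burnside's lemma, elements of $Z$ are $G$-conjugate only if they are $E$-conjugate. So the classes meeting $Z$ contribute to (1) at least

$$\sum_{x\in Z/E}k(C_E(x))=k(Z\rtimes E).$$

Thus $d:=5-k(Z\rtimes E)\ge0$. The groups with at most five classes are listed in [Bu, Note A]. Those with a nontrivial abelian normal Sylow subgroup are as follows.

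| $d$ | $Z\rtimes E$ |
|---|---|
| 3 | $C_2$ |
| 2 | $C_3,\ S_3$ |
| 1 | $C_4,\ C_2\times C_2,\ D_{10},\ A_4$ |
| 0 | $C_5,\ D_{14},\ C_7\rtimes C_3,\ C_5\rtimes C_4$ |

In each case $E$ is cyclic and acts faithfully on $Z$.

If $P$ is abelian, then $|P|\in\{2,3,4,5,7\}$. Since $k(B_0)\le|P|$ whenever $|P|\le p^2$ [BF], we get $P\cong C_5$ or $C_7$.

From now on $P$ is nonabelian, and we must show that $|P|=8$.

### Step 2. Fixed points

*We have $|E|\le l_0(G)\le3$. If $|E|=3$, then every $p'$-element of $N\setminus C_G(P)$ acts fixed-point-freely on $P$.*

The inequality $|E|\le l_0(G)$ follows from (2).

Suppose that $l_0(G)\ge4$ or $|E|=3$. In the second case there are at least two classes of nontrivial $p$-elements: for $p=7$ two such classes meet $Z$, and for $p=2$ there are elements of orders 2 and 4. So in both cases (1) forces $C_G(x)$ to have a normal $p$-complement for every $1\ne x\in P$.

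If a $p'$-element $g\in N$ centralizes such an $x$, then $[Z,g]\le Z\cap O_{p'}(C_G(x))=1$. Since $E$ is faithful on $Z$, we get $g\in C_G(P)$. This proves the assertion on fixed points.

A group with a fixed-point-free automorphism of order 2 is abelian, so $|E|$ is odd in both cases. If $l_0(G)\ge4$, then (1) also shows that all nontrivial $p$-elements are conjugate. Then $|Z|-1$ divides $|E|$, so $p=2$, and $P$ has exponent 2. This is impossible because $P$ is nonabelian.

### Step 3. Maximal essential subgroups give weights

Alperin's fusion theorem [AKO, §I.3] provides an $N$-invariant set of proper subgroups of $P$, the *essential* subgroups, with the following properties. Every $G$-conjugation map between subgroups of $P$ is a composite of restrictions of automorphisms induced by $G$ on $P$ or on essential subgroups. Each essential subgroup $R$ is centric, so it contains $Z$. Moreover $N_P(R)\in\operatorname{Syl}_p(N_G(R))$ and $O_p(\operatorname{Out}_G(R))=1$.

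Two consequences are immediate.

(i) If $Q\le P$ lies in no essential subgroup, then every conjugation map $Q\to P$ is induced by an element of $N$.

(ii) If $R$ is maximal among the essential subgroups, then its $G$-conjugates in $P$ are $N$-conjugates.

*Claim. If $R$ is a maximal essential subgroup and $L=\operatorname{Out}_G(R)$, then $z(L)\ge1$.*

Let $S$ and $M$ be the images in $L$ of $N_P(R)$ and $N_N(R)$. Then $S$ is a nontrivial, non-normal Sylow subgroup of $L$, and $S\trianglelefteq M<L$. The group $M/S$ is a section of $E$, so $e:=|M:S|\le3$.

For $R<Q\le N_P(R)$, statement (i) gives $N_G(Q)\subseteq C_G(Q)N$. By the Frattini argument, it follows that

$$N_L(\bar Q)\le M\qquad\text{for all }1\ne\bar Q\le S.$$

In particular, every $p$-singular element of $L$ is conjugate into $M$. Also, for $1<\bar Q<S$ the group $N_L(\bar Q)/\bar Q$ has the nontrivial normal $p$-subgroup $N_S(\bar Q)/\bar Q$, so it has no character of defect zero. By Theorem B, summed over all blocks, $L$ has exactly $z(L)+e$ classes of $p$-regular elements.

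Some class of $L$ misses the proper subgroup $M$, and this class is $p$-regular. If $e\le2$, then $M$ already meets $e$ different $p$-regular classes, so $z(L)\ge1$.

Suppose $e=3$ and $z(L)=0$. By Step 2 and coprime action, $M$ is a Frobenius group with kernel $S$. So the $p$-singular elements of $L$, together with the identity, number at most $|L:M|(|S|-1)+1<|L|/3$. One of the two remaining classes has more than $|L|/3$ elements, so it consists of self-centralizing involutions. Then $p$ is odd and $L$ has an abelian subgroup of index 2. Hence $S\trianglelefteq L$, a contradiction. The claim follows.

### Step 4. Counting the elements of $P$

Let $\Omega$ be the union of $Z$ and all essential subgroups. Let $s$ be the number of $N$-classes of maximal essential subgroups, and $t$ the number of $N$-classes in $P\setminus\Omega$.

By (2), (ii) and the claim, $l_0(G)\ge|E|+s$. By (i), the $t$ classes lie in distinct $G$-classes, none of which meets $\Omega$. So the count in Step 1 improves to

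$$s+t\le d,\tag{3}$$

and equality forces every element of $\Omega$ to be conjugate into $Z$.

If $s>0$, then $\Omega$ is covered by at most $s|E|$ maximal subgroups of $P$. Each of these after the first adds at most $(p-1)|P|/p^2$ elements. Hence

$$|\Omega|\le\bigl(1+s|E|(p-1)\bigr)\,|P|/p^2.\tag{4}$$

This also holds for $s=0$, when $\Omega=Z$. For $x\in P\setminus\Omega$ we have $|C_P(x)|\ge p|Z|\ge p^2$, so

$$|x^N|\le|E|\,|P:C_P(x)|\le|E|\,|P|/p^2.\tag{5}$$

Adding up the elements of $P$, we obtain

$$p^2-1\ \le\ |E|\bigl(s(p-1)+t\bigr)\ \le\ |E|\,d\,(p-1).\tag{6}$$

Thus $p+1\le|E|d$. In the table this leaves only $S_3$, $C_2$ and $A_4$. For each of them $p+1=|E|d$, so equality holds throughout (3)–(6).

For $S_3$ we have $p=3$, and equality gives $t=0$ and $s=2$. Then $l_0(G)\ge4$, contrary to Step 2.

So $p=2$ and $Z$ is elementary abelian. By equality in (3), all elements of $\Omega$ have order at most 2. As $P$ is nonabelian, there is an element $x\in P\setminus\Omega$, and equality in (5) gives $|Z|=2$.

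If $s=0$, equality in (4) gives $|P|=4|Z|=8$. If $s>0$, it shows that $\Omega$ contains a maximal subgroup $V$ of $P$, which must be elementary abelian. The endomorphism $v\mapsto[v,x]$ of $V$ has kernel $Z$ and square zero, so $|V|\le4$. Again $|P|=8$.

Hence $P\cong D_8$ or $Q_8$. ∎

## 3. Reduction of Theorem B to a count

Let $\mathcal O$ be a complete discrete valuation ring of characteristic 0 that has residue field $\mathbb F=\overline{\mathbb F}_p$ and contains the $|G|$-th roots of unity. For $H\le G$ and a class function $\tau:H\to\mathcal O$, put

$$W_n(H)=\sum\tau(u_1)\cdots\tau(u_n).$$

The sum runs over all tuples $(a,b,u_1,\dots,u_n)$ that generate $H$ and satisfy $[a,b]u_1\cdots u_n=1$.

**Proposition 1.** *If $O_p(H)=1$ and $\tau$ vanishes on $p$-regular elements, then $W_{p^m}(H)\to0$ in $\mathcal O$ as $m\to\infty$.*

We prove this in Section 4. First we deduce Theorem B.

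For a chain $\sigma=(1=Q_0<\dots<Q_r)$ of $p$-subgroups, put $|\sigma|=r$ and $G_\sigma=\bigcap_iN_G(Q_i)$. For each block $b$ of $G_\sigma$, the induced block $b^G$ is defined [KR, Lemma 3.2]. Let $k(B_\sigma)$ be the sum of $k(b)$ over the blocks $b$ with $b^G=B$. By Knörr and Robinson [KR, Theorem 4.6], Theorem B holds for all $p$-blocks of all finite groups provided that

$$\sum_{\sigma\bmod G}(-1)^{|\sigma|}k(B_\sigma)=0\tag{7}$$

for every $p$-block $B$ of positive defect of every finite group $G$.

*Proof of (7).* Let $e_B\in\mathcal OG$ be the block idempotent, and let $U$ be the sum of all $p$-elements of $G$, including 1. Put

$$T=(1-U)e_B=\sum_{g\in G}\tau(g)g.$$

Block orthogonality gives $\sum_{\chi\in\operatorname{Irr}(B)}\chi(u)\chi(g^{-1})=0$ for $p$-singular $u$ and $p$-regular $g$. Hence $\tau$ vanishes on $p$-regular elements.

Let $\omega_\chi$ be the central character of $\chi\in\operatorname{Irr}(G)$. By Frobenius's theorem, $\chi(U)$ is an integer divisible by $|G|_p$. Since $B$ has positive defect, $p$ divides $\omega_\chi(U)=\chi(U)/\chi(1)$ for $\chi\in\operatorname{Irr}(B)$. So, modulo the maximal ideal of $\mathcal O$, the value $\omega_\chi(T)$ is 1 for $\chi$ in $B$ and 0 for all other $\chi$.

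Put $T_\sigma=\sum_{g\in G_\sigma}\tau(g)g$, and let $\psi\in\operatorname{Irr}(G_\sigma)$. By the definition of block induction, $\omega_\psi(T_\sigma)$ is congruent to 1 if the block of $\psi$ induces to $B$, and to 0 otherwise. Therefore

$$k(B_\sigma)=\lim_{m\to\infty}\sum_{\psi\in\operatorname{Irr}(G_\sigma)}\omega_\psi(T_\sigma)^{p^m}.$$

By Frobenius's commutator formula, $|G_\sigma|\sum_\psi\omega_\psi(T_\sigma)^n$ is the coefficient of 1 in $\sum_{a,b\in G_\sigma}[a,b]\,T_\sigma^n$. Sorting tuples by the subgroup they generate shows that this equals $\sum_{H\le G_\sigma}W_n(H)$. So $|G|$ times the left side of (7) is

$$\lim_{m\to\infty}\ \sum_{H\le G}W_{p^m}(H)\sum_{\sigma:\,H\le G_\sigma}(-1)^{|\sigma|}.$$

Up to sign, the inner sum is the reduced Euler characteristic of the poset of nontrivial $p$-subgroups normalized by $H$. If $O_p(H)\ne1$, it is zero, by Quillen's contraction $Q\le QO_p(H)\ge O_p(H)$. If $O_p(H)=1$, then $W_{p^m}(H)\to0$ by Proposition 1. ∎

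## 4. Proof of Proposition 1

Let $n=p^m$ with $m\ge1$. The tuples counted by $W_n(H)$ describe covers of a genus-one curve with $n$ branch points. We choose the curve so that all Galois orbits of these covers have length divisible by a large power of $p$. See [Liu] for the standard facts on curves, and [SGA1] for fundamental groups.

### 4.1. A marked curve

Let $A$ be an elliptic curve over $\mathcal O$, with smooth special fibre, and let $\Delta\subset A^n$ be the diagonal. The map $A^n\to A^n/\Delta\cong A^{n-1}$ is a smooth family of genus-one curves. The divisors $D_i=\{y_i=0\}$ are sections of it. The group $\Gamma=\mathbb Z/n$ acts on the family by cyclically permuting the coordinates $y_1,\dots,y_n$.

Let $\Lambda_1$ be the completed local ring of $A^n/\Delta$ at the generic point of its special fibre. It is a discrete valuation ring with the same uniformizer as $\mathcal O$. Over $\Lambda_1$ the sections $D_i$ are disjoint.

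The group $\Gamma$ acts faithfully on the residue field $\kappa_1$ of $\Lambda_1$. So $\Lambda_1$ is an unramified Galois extension of $\Lambda=\Lambda_1^\Gamma$. Let $K$ be the fraction field of $\Lambda$, and $\kappa=\kappa_1^\Gamma$ its residue field.

By Galois descent, the family and the divisor $\sum D_i$ give a smooth projective genus-one curve $\mathcal X$ over $\Lambda$, with a divisor $\mathcal D$ that is étale of degree $n$. Let $(X,D)$ be the special fibre. Thus $X_{\kappa_1}$ is the generic fibre of $A^n_{\mathbb F}\to(A^n/\Delta)_{\mathbb F}$.

**Lemma 2.** *For every closed point $x\in X$, the integer $n$ divides $2[\kappa(x):\kappa]$.*

*Proof.* Pull $x$ back to $X_{\kappa_1}$ and take its closure in $A^n_{\mathbb F}$. This is a $\Gamma$-invariant divisor. Its line bundle $\mathcal L$ has degree $[\kappa(x):\kappa]$ on every fibre of the family, and in particular on $\Delta_{\mathbb F}$.

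For $v\in\mathbb Z^n$, let $q(v)$ be the degree of the pullback of $\mathcal L$ along $y\mapsto(v_1y,\dots,v_ny)$. By the theorem of the cube, $q$ is a quadratic form. So $2q(v)=\sum b_{ij}v_iv_j$ for a symmetric integer matrix $(b_{ij})$. This matrix is circulant by $\Gamma$-invariance. Hence

$$2[\kappa(x):\kappa]=2q(1,\dots,1)=n\sum_jb_{1j}.\qquad∎$$

### 4.2. A Hurwitz inequality for inseparable maps

For a reduced curve $C$ finite over $X$, let $D_C$ be the reduced preimage of $D$, and put

$$\varepsilon(C)=-2\chi(\mathcal O_C)+\deg D_C.$$

Here the Euler characteristic and the degree are taken over the ground field $\kappa$.

**Lemma 3.** *Let $C$ be a regular integral curve, and let $f:C\to X$ be a finite map of inseparable degree $p^r$. Then $\varepsilon(C)\ge(n-r)\deg f$.*

*Proof.* Replace $C$ by a component of $C_{\kappa_1}$, and $X$ and $\kappa$ by $X_{\kappa_1}$ and $\kappa_1$. This étale base change alters neither $r$ nor $\varepsilon(C)/\deg f$.

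We use differentials over $\mathbb F$, rather than over $\kappa$. Put $\mathcal E_C=\Omega_{C/\mathbb F}(\log D_C)$. This is a vector bundle of rank $n$. At a closed point, call a uniformizer together with lifts of a $p$-basis of the residue field a system of *coordinates*. Their differentials form a local basis of $\mathcal E_C$, with the convention that at points of $D_C$ the uniformizer $t$ contributes $dt/t$ in place of $dt$.

Since $C$ is regular and $\mathbb F$ is perfect, $C$ is the generic fibre of a morphism of smooth $\mathbb F$-varieties. So $\det\Omega_{C/\mathbb F}$ is isomorphic to the dualizing sheaf of $C/\kappa$, and $\deg\mathcal E_C=\varepsilon(C)$.

On $X$, the invariant differentials of the $n$ factors of $A^n$ give

$$\mathcal E_X\cong\bigoplus_{i=1}^n\mathcal O_X(D_i),$$

a sum of line bundles of degree 1. For a bundle on a curve over $X$, let $\mu$ denote its degree divided by the degree of that curve over $X$. We obtain:

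$(*)$ *If $f^*\mathcal E_X\to\mathcal I$ is a generically surjective map of vector bundles on $C$, then $\mu(\mathcal I)\ge\operatorname{rank}\mathcal I$.*

Indeed, a suitable sum of $\operatorname{rank}\mathcal I$ of the line bundles maps generically isomorphically to $\mathcal I$, and we take determinants.

We prove $\mu(\mathcal E_C)\ge n-r$ by induction on $r$. If $r=0$, apply $(*)$ with $\mathcal I=\mathcal E_C$.

Let $r>0$. Write $F$ for the function field of $C$, and put $F'=\kappa(X)F^p$. Then $[F:F']=p^a$ with $1\le a\le r$. Let $C'$ be the normalization of $X$ in $F'$, and let $g:C\to C'$ be the induced map. Let $\mathcal K$, $\mathcal I$ and $\mathcal V$ be the kernel, image and cokernel of $g^*\mathcal E_{C'}\to\mathcal E_C$. We claim that they are vector bundles and that

$$\mathcal K\cong\operatorname{Fr}^*\mathcal V,\tag{8}$$

where $\operatorname{Fr}$ is the absolute Frobenius map of $C$.

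To see this, take a closed point of $C$ and its image in $C'$. Their residue fields satisfy $\lambda\supseteq\lambda'\supseteq\lambda^p$. Choose local functions $x_i$ on $C$ lifting a $p$-basis of $\lambda/\lambda'$, and $w_j$ on $C'$ lifting a $p$-basis of $\lambda'/\lambda^p$. The ramification index is 1 or $p$. If it is 1, add a uniformizer of $C'$ to the $w_j$. If it is $p$, add a uniformizer of $C$ to the $x_i$.

Then $(x_i,w_j)$ are coordinates on $C$, and $(x_i^p,w_j)$ are coordinates on $C'$. So $\mathcal K$, $\mathcal I$ and $\mathcal V$ have local bases $d(x_i^p)$, $dw_j$ and $dx_i$ respectively, with the logarithmic convention above. The well-defined $p$-linear map

$$\Omega_{F/F'}\to F\otimes_{F'}\Omega_{F'/\mathbb F},\qquad u\,dv\mapsto u^p\otimes d(v^p),$$

takes the local basis of $\mathcal V$ to that of $\mathcal K$. This proves (8).

It follows that $\mu(\mathcal E_C)=\mu(\mathcal I)+\mu(\mathcal V)$ and $\mu(\mathcal E_{C'})=\mu(\mathcal I)+p\,\mu(\mathcal V)$. Hence

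$$\mu(\mathcal E_C)=\tfrac1p\,\mu(\mathcal E_{C'})+\bigl(1-\tfrac1p\bigr)\mu(\mathcal I).$$

By induction, $\mu(\mathcal E_{C'})\ge n-r$. Since $F'=\kappa(X)F^p$, the map $f^*\mathcal E_X\to\mathcal I$ is generically surjective. So $(*)$ gives $\mu(\mathcal I)\ge n-a\ge n-r$. The lemma follows. ∎

### 4.3. Galois orbits of covers

Put $\mathcal U=\mathcal X_K\setminus\mathcal D_K$. By Riemann's existence theorem, $\Pi=\pi_1(\mathcal U_{\bar K})$ is the profinite group with generators $a,b,u_1,\dots,u_n$ and the single relation $[a,b]u_1\cdots u_n=1$. The $u_i$ are the standard generators of inertia groups at the marked points.

Let $\Sigma$ be the finite set of surjections $\phi:\Pi\to H$ for which all $\phi(u_i)$ are $p$-singular, taken up to $H$-conjugacy. Then

$$W_n(H)=|H:Z(H)|\sum_{[\phi]\in\Sigma}\ \prod_i\tau(\phi(u_i)).$$

The group $\operatorname{Gal}(\bar K/K)$ acts on $\Pi$ by outer automorphisms. It permutes the conjugacy classes of the $u_i$, up to raising them to the power given by the cyclotomic character. Since $K$ contains the $|H|$-th roots of unity, it acts on $\Sigma$ and preserves $\prod_i\tau(\phi(u_i))$. Proposition 1 therefore follows from the next lemma, which forces $s\to\infty$ uniformly as $n\to\infty$.

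**Lemma 4.** *Let $O_p(H)=1$. If the length of a Galois orbit on $\Sigma$ has $p$-part $p^s$, then*

$$n\le2p^s\,(s+\log_p|H|)\,|H|.$$

*Proof.* We reduce a cover modulo $p$ and bound the size of its singularities from both sides.

**A model of the cover.** Let $K'$ be the fixed field of the stabilizer of a member $[\phi]$ of the orbit, so that $[K':K]_p=p^s$. Conjugation by an element of $\pi_1(\mathcal U_{K'})$ changes $\phi$ by a unique inner automorphism of $H$. This extends $\Pi\to H/Z(H)$ to a homomorphism $\pi_1(\mathcal U_{K'})\to H/Z(H)$.

Since $O_p(H)=1$, the centre $Z(H)$ is a $p'$-group and $O_p(H/Z(H))=1$. We may therefore replace $H$ by $H/Z(H)$. We then have a geometrically connected $H$-Galois cover of $\mathcal X_{K'}$. It is unramified outside $\mathcal D$, and its ramification indices over $\mathcal D$ are divisible by $p$.

Let $\mathcal Y$ be the normalization in this cover of the base change of $\mathcal X$ to the valuation ring of $K'$. Let $Y$ be its special fibre, a curve over the residue field $\kappa'$ of $K'$.

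**Making $Y$ reduced.** We use the following case of Epp's theorem [Ep]. Let $\mathcal O\subset V$ be an extension of discrete valuation rings, with the residue field of $V$ finitely generated over $\mathbb F$. Then there is a finite extension $K_0$ of $\operatorname{Frac}\mathcal O$ such that, after base change to $K_0$ and normalization, all ramification indices over $K_0$ are 1.

Finite extensions of $K_0$ are given by Eisenstein polynomials, so this property persists when $K_0$ is enlarged. We may thus take $K_0$ Galois over $\operatorname{Frac}\mathcal O$.

Apply this to the local rings of $\mathcal Y$ at the generic points of $Y$. The field $KK_0$ still has residue field $\kappa$, and $[K'K_0:KK_0]$ divides $[K':K]$. After replacing $K'$ by $K'K_0$, we therefore have

$$[\kappa':\kappa]_p\le p^s,$$

and $Y$ is generically reduced. Being a Cartier divisor on a normal surface, $Y$ is then reduced. It is connected by Zariski's connectedness theorem.

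From now on, degrees and Euler characteristics on the special fibre are taken over $\kappa'$. Let $\nu:C\to Y$ be the normalization, and put

$$\delta=\dim_{\kappa'}H^0(Y,\nu_*\mathcal O_C/\mathcal O_Y).$$

**Upper bound for $\delta$.** On the generic fibre of $\mathcal Y$, the Riemann–Hurwitz formula says that $-2\chi$ plus the degree of the reduced preimage of $\mathcal D$ equals $n|H|$. By flatness, $\chi$ is the same on both fibres. The closure of that reduced preimage is finite and flat over the valuation ring, and it contains $D_Y$ by going-down. Hence

$$\varepsilon(Y)\le n|H|.\tag{9}$$

Next, $\chi(\mathcal O_C)=\chi(\mathcal O_Y)+\delta$. Also $\deg D_C-\deg D_Y\le\delta$, because $\nu_*\mathcal O_C/\mathcal O_Y$ maps onto $\nu_*\mathcal O_{D_C}/\mathcal O_{D_Y}$. So

$$\varepsilon(C)\le\varepsilon(Y)-\delta\le n|H|-\delta.$$

The degrees of the components of $C$ over $X_{\kappa'}$ add up to $|H|$. Each component has inseparable degree at most $p^s|H|$ over $X$. Apply Lemma 3 to each component, divide by $[\kappa':\kappa]$, and add. This gives $\varepsilon(C)\ge(n-s-\log_p|H|)\,|H|$. Therefore

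$$\delta\le(s+\log_p|H|)\,|H|.\tag{10}$$

**The number $\delta$ is positive.** Suppose $\delta=0$. Then $Y$ is regular and connected, hence integral. The extension $\kappa'(Y)/\kappa'(X)$ is normal of degree $|H|$, and the decomposition group $H$ maps onto its automorphism group. The order of the kernel is thus the inseparable degree, a power of $p$. Since $O_p(H)=1$, the kernel is trivial. So $Y\to X_{\kappa'}$ is a separable Galois cover with group $H$.

Take an element of order $p$ in an inertia group over $\mathcal D$ on the generic fibre. It acts trivially on the closure of the corresponding point. Hence it lies in the inertia group of a point of $D_Y$, and the cover $Y\to X_{\kappa'}$ is not tame at that point.

The different exponents $d_y$ and ramification indices $e_y$ satisfy $d_y\ge e_y-1$, with equality only at tame points. As $X$ has genus one, Riemann–Hurwitz gives

$$\varepsilon(Y)\ge\sum_{y\in D_Y}(d_y+1)\deg y>\sum_{y\in D_Y}e_y\deg y=n|H|.$$

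This contradicts (9).

**Lower bound for $\delta$.** Since $\delta>0$, we have $\delta\ge[\kappa'(y):\kappa']$ for some closed point $y\in Y$. Lemma 2, applied to the image of $y$ in $X$, shows that $n$ divides $2[\kappa'(y):\kappa']\,[\kappa':\kappa]$. As $n$ is a power of $p$ and $[\kappa':\kappa]_p\le p^s$, we get $\delta\ge n/(2p^s)$. Together with (10), this proves the lemma. ∎

This completes the proof of Proposition 1, and hence of Theorems B and A.
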